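# Type I blow-up for subcritical parabolic equations without scale invariance, in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen and Zaag found a Lyapunov functional, the blow-up rate and the blow-up limit for a logarithmic perturbation of the subcritical equation $u_t=\Delta u+|u|^{p-1}u$ on $\mathbb R^n$. We construct a different Lyapunov functional, which needs no approximate scale invariance. With it we prove that all solutions, of any sign, obey the ODE blow-up rate when the nonlinearity satisfies an Ambrosetti–Rabinowitz condition and has subcritical upper growth index. The result holds in every open set, for gradient systems, for bounded measurable diffusion coefficients, and for the fractional Laplacian. For the Laplacian and any continuous, asymptotically odd, regularly varying subcritical nonlinearity, we also find the exact blow-up limit.

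## 1. Introduction

### 1.1 Known results

Consider $u_t=\Delta u+f(u)$, and let $p>1$ with $(n-2)p<n+2$. Blow-up is of *type I* if it occurs at the rate of the ODE $u'=f(u)$. For solutions that may change sign, the main results on this rate are the following.

* For $f=|u|^{p-1}u$, it was proved by Giga and Kohn [GK1] in part of the range of $p$. Giga, Matsui and Sasayama [GMS] covered the whole range in $\mathbb R^n$ and in convex domains. Miura, Takahashi and Zhanpeisov [MTZ] covered uniformly $C^{2+\gamma}$ domains.
* For $f=|u|^{p-1}u\,(1+c\log^{-a}(2+u^2))$ on $\mathbb R^n$, it was proved by Nguyen [N] for $a>1$ and by Nguyen and Zaag [NZ] for $a>0$.
* For $f=|u|^{p-1}u\log^a(2+u^2)$, $a\in\mathbb R$, on $\mathbb R^n$, it was proved by Hamza and Zaag [HZ].

For *nonnegative* solutions, Quittner's Liouville theorem [Q2] gives the rate for every regularly varying $f$ of index $p$ (Souplet [S2]; see [QS1] for systems). Quittner and Souplet [QS1, §1] remark that it is not clear whether the method of [HZ] for sign-changing solutions applies to this whole class.

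The blow-up limit is known for general $f$ under quantitative conditions on its derivatives at infinity; see Chabi [C] and Fujishima, Ichiya and Ioku [FII]. A priori bounds away from the blow-up time are known for $f$ lying between two sufficiently close powers [Q1]. See [Q3] for a priori estimates in nonlocal problems.

### 1.2 Setting

Let $\Omega\subset\mathbb R^n$ be any nonempty open set. We study
$$
u_t=\mathcal Lu+f(x,u)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ outside }\Omega,\qquad u(0)=u_0\in L^\infty(\Omega;\mathbb R^N). \tag{1.1}
$$
The operator $\mathcal L$ acts componentwise, has order $\alpha$, and is one of the following:

* $\alpha=2$ and $\mathcal L=\operatorname{div}(A(x)\nabla)$, with $A$ measurable, symmetric and $K^{-1}\le A\le K$;
* $0<\alpha<2$ and $\mathcal L=-(-\Delta)^{\alpha/2}$.

Its form domain $V$ is the closure of $C_c^\infty(\Omega)$ in $H^{\alpha/2}(\mathbb R^n)$. The semigroup $S(t)=e^{t\mathcal L}$ has a kernel satisfying
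$$
0\le S(t,x,y)\le Ct^{-n/\alpha}\bigl(1+t^{-1/\alpha}|x-y|\bigr)^{-n-\alpha},\qquad \int S(t,x,y)\,dy\le1, \tag{1.2}
$$
with $C$ independent of $\Omega$. Indeed, it is dominated by the kernel on $\mathbb R^n$, for which see [D, Ch. 3] and [BG].

A *solution on* $[0,T)$ is a measurable function, bounded on $\Omega\times[0,T']$ for each $T'<T$, such that for every $t<T$
$$
u(t)=S(t)u_0+\int_0^tS(t-s)f(\cdot,u(s))\,ds .
$$
This includes the usual bounded classical solutions. The time $T$ need not be maximal. We write $M(t)=\|u(t)\|_\infty$, and say that $u$ *blows up at* $T<\infty$ if $M$ is unbounded.

We assume that $f=\nabla_zF$, where $F:\mathbb R^n\times\mathbb R^N\to\mathbb R$ is measurable in $x$, is $C^1$ in $z$, and $F(x,0)=0$. We also assume the following, for some constants $K\ge1$, $\mu>2$ and
$$
1<p_1\le p_2,\qquad (n-\alpha)p_2<n+\alpha .
$$

**(H1)** There is a continuous $g:[0,\infty)\to[0,\infty)$ with $g(1)=1$ and
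$$
K^{-1}\lambda^{p_1}g(s)\le g(\lambda s)\le K\lambda^{p_2}g(s)\qquad(s>0,\ \lambda\ge1).
$$

**(H2)** With $G(s)=sg(s)$, for all $x$ and $z$,
$$
|f(x,z)|\le K(1+g(|z|)),\qquad z\cdot f(x,z)-\mu F(x,z)\ge K^{-1}G(|z|)-K .
$$

Only large values of $s$ matter: a positive continuous $g$ satisfying (H1) for large $s$ can be redefined on a bounded interval so that $g(s)=s^{p_1}$ on $[0,1]$.

A constant is *structural* if it depends only on $n,N,\alpha,p_1,p_2,\mu,K$. The ODE rate is the decreasing bijection $\Psi$ of $(0,\infty)$ defined by
$$
\int_{\Psi(\tau)}^\infty\frac{ds}{g(s)}=\tau .
$$

### 1.3 Results

**Theorem 1 (blow-up rate).** *Assume (H1) and (H2), and let $u$ solve (1.1) on $[0,T)$.*

*(a) If $T<\infty$, then*
$$
\|u(t)\|_\infty\le C\,\Psi(T-t)\qquad(0\le t<T),
$$
*where $C$ depends only on the structural constants and on upper bounds for $\|u_0\|_\infty$ and $T$.*

*(b) There is a structural constant $C$, independent of $u$ and $\Omega$, such that if $u$ blows up at $T$, then*
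$$
C^{-1}\le\liminf_{t\to T}\frac{\|u(t)\|_\infty}{\Psi(T-t)}\le\limsup_{t\to T}\frac{\|u(t)\|_\infty}{\Psi(T-t)}\le C .
$$

*(c) If $|\Omega|<\infty$ and $T\le\infty$, then $\|u(t)\|_\infty\le C\,\Psi(\min\{1,T-t\})$, where $C$ depends only on the structural constants and on upper bounds for $\|u_0\|_\infty$ and $|\Omega|$.*

A point $a\in\overline\Omega$ is a *blow-up point* if $u$ is unbounded in every neighbourhood of $(a,T)$.

**Theorem 2 (blow-up limit).** *Let $\mathcal L=\Delta$, $N=1$, $p>1$ and $(n-2)p<n+2$. Let $f\in C(\mathbb R)$ be positive for large positive arguments and satisfy*
$$
\lim_{\lambda\to+\infty}\frac{f(\lambda z)}{f(\lambda)}=|z|^{p-1}z\qquad\text{for every }z\ne0 . \tag{1.3}
$$
*Then (H1) and (H2) hold with $g(s)=f(s)$ for large $s$. Suppose that $u$ blows up at $T$.*

*(a) For any open set $\Omega$ and any blow-up point $a\in\Omega$, there is $\iota\in\{-1,1\}$ such that*
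$$
\frac{u(a+y\sqrt{T-t},t)}{\Psi(T-t)}\longrightarrow\iota\quad\text{as }t\to T,\text{ locally uniformly in }y\in\mathbb R^n .
$$

*(b) If $\Omega=\mathbb R^n$, or $\Omega$ is a $C^1$ domain with compact boundary, then $\|u(t)\|_\infty/\Psi(T-t)\to1$, and no boundary point is a blow-up point.*

The Lyapunov functional behind these results is given in Theorem 3 below.

### 1.4 What is new

Theorem 1 covers the following classes. To our knowledge, the first three are new for sign-changing solutions even when $\mathcal L=\Delta$ and $\Omega=\mathbb R^n$.

1. **Perturbations with no decay.** Take $f=|z|^{p-1}z+h(z)$, with $h$ continuous and
$$\eta:=\limsup_{|z|\to\infty}\frac{|h(z)|}{|z|^p}<\frac{p-1}{p+3}.$$
Here $g=s^p$, and (H2) follows from $(1-\eta)(p+1)>2(1+\eta)$. If $\eta=0$, Theorem 2 also applies. In [NZ], $h$ is one explicit function with logarithmic decay relative to $|z|^p$.
2. **All $f$ satisfying (1.3).** This settles, for asymptotically odd $f$, the case raised in [QS1]. No derivative of $f$ and no rate in (1.3) is needed, for either the blow-up rate or the limit.
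3. **Nonlinearities with no limiting exponent.** For scalar $f(z)$ it suffices that $F(z)$ and $F(-z)$ are positive and comparable for large $z$, and that
$$
2<\liminf_{|z|\to\infty}\frac{zf(z)}{F(z)}\le\limsup_{|z|\to\infty}\frac{zf(z)}{F(z)}<\frac{2n}{(n-\alpha)_+}.
$$
Take $g(s)=F(s)/s$ for large $s$. An example is $F=|z|^{m+d\sin\log\log|z|}$ for large $|z|$, with both numbers $m\pm\sqrt2\,d$ in this range.
4. **Systems and rough coefficients.** For instance, $F=b(x)F_0(z)$, where $b$ is measurable and lies between two positive constants, and $F_0\in C^1(\mathbb R^N)$ is positive off the origin and homogeneous of degree $p+1$, with $p$ subcritical.

For the pure power, Theorem 1 removes all boundary regularity from [MTZ] and allows measurable $A$. It also gives the type I rate for the fractional heat equation in the whole subcritical range, which we believe is new.

For the Laplacian, subcriticality cannot be dropped. Type II blow-up occurs at the critical power, for example when $n=4$ [Sc], and at every supercritical power [QS2]. We do not address the finer expansions in [NZ, Theorems 3 and 4].

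**Method.** The proofs in [GK1, GMS, N, NZ, HZ, MTZ] use the Giga–Kohn energy, whose monotonicity comes from scale invariance. We instead localize the ordinary energy with a shrinking weight that is much wider than the heat kernel. The shrinking produces a coercive term that absorbs the energy flux.

We borrow Levine's blow-up argument [L], as used in [GK1]. We also use the idea of varying the centre of a weighted energy to obtain Morrey bounds (see [S1] and its references), and a doubling argument in the spirit of [PQS].

## 2. Preliminaries

In Sections 2–4, $c$ and $C$ denote positive structural constants, and $\asymp$ means comparability up to such constants. Solutions are extended by zero outside $\Omega$. Integrals are over $\mathbb R^n$ unless stated otherwise.

### 2.1 Scales

Let $\Theta(s)=\int_s^\infty dr/g(r)=\Psi^{-1}(s)$. By (H1) and a change of variables, $\Theta(s)\asymp s/g(s)$, and
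$$
K^{-1}\lambda^{1-p_2}\le\Theta(\lambda s)/\Theta(s)\le K\lambda^{1-p_1}\qquad(\lambda\ge1).
$$
Hence $\Psi(1)\asymp1$ and, for $0<\sigma\le\tau$,
$$
g(\Psi(\tau))\asymp\frac{\Psi(\tau)}\tau,\qquad c\Bigl(\frac\tau\sigma\Bigr)^{\frac1{p_2-1}}\le\frac{\Psi(\sigma)}{\Psi(\tau)}\le C\Bigl(\frac\tau\sigma\Bigr)^{\frac1{p_1-1}}. \tag{2.1}
$$
Using (H1) again,
$$
G(\lambda\Psi(\tau))\ge c\min\{\lambda^{p_1+1},\lambda^{p_2+1}\}\,\frac{\Psi(\tau)^2}\tau\qquad(\lambda\ge0). \tag{2.2}
$$
Also $|F(x,z)|\le C(1+G(|z|))$.

The natural energy scale on a ball of radius $\tau^{1/\alpha}$ is
$$
W(\tau)=\tau^{n/\alpha-1}\Psi(\tau)^2 .
$$
Define $\beta$ by $2\beta=\frac{p_2+1}{p_2-1}-\frac n\alpha$. Subcriticality says exactly that $\beta>0$. By (2.1),
$$
W(\tau)\le C(\sigma/\tau)^{2\beta}\,W(\sigma)\qquad(0<\sigma\le\tau), \tag{2.3}
$$
and $W(\sigma)\asymp W(\tau)$ when $\tau/2\le\sigma\le\tau$.

### 2.2 Weighted identities

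For scalar functions $v,w$, set $\Gamma(v,w)=A\nabla v\cdot\nabla w$ if $\alpha=2$. If $\alpha<2$, set
$$
\Gamma(v,w)(x)=\frac{c_{n,\alpha}}2\int\frac{(v(x)-v(y))(w(x)-w(y))}{|x-y|^{n+\alpha}}\,dy ,
$$
where $c_{n,\alpha}$ is the normalizing constant of $(-\Delta)^{\alpha/2}$. In both cases the bilinear form of $-\mathcal L$ is $\int\Gamma(v,w)$.

Multiplication by a bounded Lipschitz function $\phi$ preserves $V$, and
$$
\int\Gamma(v,w\phi)=\int\phi\,\Gamma(v,w)+\int w\,\Gamma(v,\phi)\qquad(v,w\in V). \tag{2.4}
$$
For $\alpha<2$, this follows by writing
$$w(x)\phi(x)-w(y)\phi(y)=\phi(x)(w(x)-w(y))+w(y)(\phi(x)-\phi(y))$$
and exchanging $x$ and $y$ in the second resulting integral.

For vector-valued $v$, put $\Gamma(v)=\sum_i\Gamma(v^i,v^i)$ and take $\Gamma(v,\phi)$ componentwise. Our weights are
$$
\rho_{a,R}(x)=(1+|x-a|/R)^{-n-\alpha}.
$$

**Lemma 1.** *If $\rho=\rho_{a,R}$ and $\phi$ is Lipschitz with $|\phi|+R|\nabla\phi|\le\rho$, then*
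$$
\int|w|\,|\Gamma(v,\phi)|\le CR^{-\alpha/2}\Bigl(\int|w|^2\rho\Bigr)^{1/2}\Bigl(\int\Gamma(v)\rho\Bigr)^{1/2}.
$$

*Proof.* For $\alpha=2$ this is the Cauchy–Schwarz inequality. For $\alpha<2$, rescale to $a=0$, $R=1$. By symmetry,
$$
\int\Gamma(v)\rho=\frac{c_{n,\alpha}}4\iint\frac{|v(x)-v(y)|^2}{|x-y|^{n+\alpha}}(\rho(x)+\rho(y))\,dx\,dy .
$$
By Cauchy–Schwarz in $(x,y)$, it therefore suffices to show that
$$
\int\frac{|\phi(x)-\phi(y)|^2}{\rho(x)+\rho(y)}\,\frac{dy}{|x-y|^{n+\alpha}}\le C\rho(x).
$$
For $|x-y|\le1$, the integrand is at most $C\rho(x)|x-y|^{2-n-\alpha}$. For $|x-y|>1$, it is at most $C(\rho(x)+\rho(y))\rho(x-y)$. Finally $\rho*\rho\le C\rho$, because $\rho$ is integrable and one of $|y|$, $|x-y|$ is at least $|x|/2$. ∎

For a solution $u$ and a weight $\phi$, write
$$
E[\phi](t)=\int\Bigl(\tfrac12\Gamma(u)-F(x,u)\Bigr)\phi\,dx .
$$

**Lemma 2.** *Let $\omega=\rho_{a,1}$ and $0<t_1<t_2<T$. Then $u\in H^1(t_1,t_2;L^2(\omega\,dx))$, and $\int\Gamma(u)\omega$ is bounded on $[t_1,t_2]$.*

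*Let $\phi(x,t)$ be Lipschitz, with $(|\phi|+|\nabla\phi|+|\phi_t|)/\omega$ bounded. Then $E[\phi]$ is absolutely continuous on $[t_1,t_2]$, and for a.e. $t$,*
$$
\int u\cdot u_t\,\phi=\int\bigl(u\cdot f(x,u)-\Gamma(u)\bigr)\phi-\int u\cdot\Gamma(u,\phi), \tag{2.5}
$$
$$
\frac d{dt}E[\phi]=-\int|u_t|^2\phi-\int u_t\cdot\Gamma(u,\phi)+E[\phi_t]. \tag{2.6}
$$
*For $0<t<T$ with $t\le1$,*
$$
t\int\Gamma(u(t))\,\omega\le C\Bigl(\|u_0\|_\infty^2+\sup_{s\le t}\|f(\cdot,u(s))\|_\infty^2\Bigr). \tag{2.7}
$$
*If $|\Omega|<\infty$, all this also holds for $\omega\equiv1$, with $C|\Omega|$ in place of $C$.*

*Proof.* First consider $v_t=\mathcal Lv+\xi$, with $v(0)\in L^2(\Omega)$ and $\xi\in L^2(\Omega\times(0,t_2))$. By the standard theory for self-adjoint operators, $v\in C([0,t_2];L^2)\cap L^2(0,t_2;V)$. Away from $t=0$, $v$ is continuous in $V$, and $v_t,\mathcal Lv$ are square integrable in space-time.

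Testing with $v\phi$ and using (2.4) gives (2.5) for $v$, with $\xi$ in place of $f$. Moreover,
$$
\frac d{dt}\,\frac12\int\Gamma(v)\phi=-\int\mathcal Lv\cdot v_t\,\phi-\int v_t\cdot\Gamma(v,\phi)+\frac12\int\Gamma(v)\phi_t .
$$
This follows from (2.4) for time mollifications of $v$, and then for $v$ by passing to the limit.

Substitute $\mathcal Lv=v_t-\xi$. Take $\phi=\omega$ in the first identity and $\phi=t\omega$ in the second. Note that $t\int\Gamma(v)\omega\to0$ along a sequence $t\to0$. Lemma 1 and the inequalities of Young and Gronwall then give
$$
\sup_{0<t\le t_2}\int(|v|^2+t\Gamma(v))\omega+\int_0^{t_2}\!\!\int(\Gamma(v)+t|v_t|^2)\omega\le Ce^{Ct_2}\Bigl(\int|v(0)|^2\omega+\int_0^{t_2}\!\!\int|\xi|^2\omega\Bigr).
$$

Now let $v_k$ have data $u_0\mathbf 1_{\{|x|<k\}}$ and $\xi_k=f(x,u)\mathbf 1_{\Omega\cap\{|x|<k\}}$. By (1.2), $v_k(t)\to u(t)$ boundedly a.e. The last estimate, applied to $v_k-v_j$, shows that $(v_k)$ is Cauchy in the norms on its left side. So the estimate passes to $u$, and by Lemma 1 so do the two identities.

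Subtracting the chain rule for $\int F(x,u)\phi$ gives (2.6). The chain rule applies because $u$ is bounded and lies in $H^1(t_1,t_2;L^2(\omega\,dx))$. If $|\Omega|<\infty$, no truncation or weight is needed. ∎

## 3. The Lyapunov functional

**Theorem 3.** *There are structural constants $\varepsilon\in(0,1]$ and $C_*>0$ with the following property. Let $u$ be a solution on $[0,T)$, let $a\in\mathbb R^n$, and let $b\le T$ be finite. Put $\tau=b-t$, $R=(\tau/\varepsilon)^{1/\alpha}$, $\rho=\rho_{a,R}$, and*
$$
\mathcal J(t)=\tau^\beta E[\rho](t)-C_*\int_\tau^1\sigma^{\beta-1}W(\sigma)\,d\sigma .
$$
*On the interval where $t>0$ and $0<\tau\le1$, the function $\mathcal J$ is locally absolutely continuous, and*
$$
\mathcal J'(t)\le-c\,\tau^\beta\int\Bigl(|u_t|^2+\frac{\Gamma(u)+G(|u|)}\tau\Bigr)\rho\quad\text{a.e.}, \tag{3.1}
$$
$$
\mathcal J(t)\ge-C\tau^\beta W(\tau). \tag{3.2}
$$

*Proof.* Set
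$$
Z=\int|u_t|^2\rho,\quad D=\int\Gamma(u)\rho,\quad P=\int G(|u|)\rho,\quad I=\int|u|^2\rho,\quad m=\int\rho .
$$
Until $\varepsilon$ is fixed, all constants are independent of it.

**Proof of (3.1).** With $r=|x-a|/R$,
$$
\partial_t(\tau^\beta\rho)=-\tau^{\beta-1}\chi,\qquad \chi=\Bigl(\beta+\frac{n+\alpha}\alpha\,\frac r{1+r}\Bigr)\rho .
$$
Both $\phi=\rho$ and $\phi=\chi$ satisfy $c\rho\le\phi\le C\rho$ and $R|\nabla\phi|\le C\rho$. Rewrite (2.5) as
$$
\int u\cdot u_t\,\phi=-\mu E[\phi]+\Bigl(\frac\mu2-1\Bigr)\int\Gamma(u)\phi+\int(u\cdot f-\mu F)\phi-\int u\cdot\Gamma(u,\phi). \tag{3.3}
$$
By Lemma 1, the last integral has absolute value at most $C(ID/\tau)^{1/2}$. Since $\mu>2$, (H2) and Young's inequality give
$$
\int u\cdot u_t\,\phi\ge-\mu E[\phi]+c(D+P)-C\Bigl(m+\frac I\tau\Bigr)\qquad(\phi=\rho\text{ or }\chi). \tag{3.4}
$$

Apply (2.6) to the weight $\tau^\beta\rho$. Bound the flux by Lemma 1, and bound $-E[\chi]$ by (3.4):
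$$
\begin{aligned}
\tau^{-\beta}\frac d{dt}\bigl(\tau^\beta E[\rho]\bigr)
&=-Z-\int u_t\cdot\Gamma(u,\rho)-\frac1\tau E[\chi]\\
&\le-Z+C\Bigl(\frac{\varepsilon ZD}\tau\Bigr)^{1/2}+\frac1\tau\Bigl[C(IZ)^{1/2}-c(D+P)+C\Bigl(m+\frac I\tau\Bigr)\Bigr]\\
&\le-\frac Z2+\frac1\tau\Bigl[C\varepsilon D-c(D+P)+C\Bigl(m+\frac I\tau\Bigr)\Bigr].
\end{aligned}\tag{3.5}
$$
Fix $\varepsilon$ so that $C\varepsilon\le c/2$ in the last line. Then $m\asymp\tau^{n/\alpha}$, so $m\le CW(\tau)$ for $\tau\le1$.

Put $\nu=(p_1+1)/2>1$. The minimum in (2.2) is at least $\lambda^{2\nu}-1$. Jensen's inequality for the probability measure $\rho\,dx/m$ therefore gives
$$
\frac P{W(\tau)}\ge c\Bigl(\frac I{\tau W(\tau)}\Bigr)^{\nu}-C . \tag{3.6}
$$
In particular, $I/\tau\le\eta P+C_\eta W(\tau)$ for every $\eta>0$. Inserting this in (3.5), with $\eta$ small, gives
$$
\frac d{dt}\bigl(\tau^\beta E[\rho]\bigr)\le-c\,\tau^\beta\Bigl(Z+\frac{D+P}\tau\Bigr)+C_*\tau^{\beta-1}W(\tau)
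$$
for a structural $C_*$. This is (3.1).

**Proof of (3.2).** By (2.3), $\int_\tau^1\sigma^{\beta-1}W(\sigma)\,d\sigma\le C\tau^\beta W(\tau)$. So it suffices to show that $E[\rho]\ge-CW(\tau)$.

Fix a time $t_1$ in the interval. Write $\tau_1=b-t_1$, $W_1=W(\tau_1)$ and $E[\rho](t_1)=-LW_1$. We must bound $L$ from above.

On $[t_1,t_1+\tau_1/2]$ we have $\tau\asymp\tau_1$ and $W(\tau)\asymp W_1$. The monotonicity of $\mathcal J$ gives $\tau^\beta E[\rho]\le\tau_1^\beta(C_1-L)W_1$ there. We may assume $L>C_1$, and then $E[\rho]\le(C_1-L)W_1$ on this interval.

Since $|\rho_t|\le C\rho/\tau$, (3.4) and (3.6) imply
$$
I'\ge-2\mu E[\rho]+cP-CW(\tau).
$$
By (3.6) again, $Y=I/(\tau_1W_1)$ satisfies
$$
\tau_1Y'\ge2\mu L-C_2+cY^\nu\qquad\text{a.e. on }[t_1,t_1+\tau_1/2].
$$
The function $Y$ is nonnegative and absolutely continuous on this interval, which ends before $T$. If $2\mu L>C_2$, it follows that
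$$
\frac12\le\int_0^\infty\frac{dy}{2\mu L-C_2+cy^\nu}.
$$
The right side tends to zero as $L\to\infty$. Hence $L\le C$. ∎

## 4. From energy to the supremum norm

For $0<t_0<T$ put
$$
Q(t_0)=\sup_{a\in\mathbb R^n}\int\bigl(\Gamma(u(t_0))+G(|u(t_0)|)\bigr)\rho_{a,1}.
$$
This is finite by (2.7), applied after a time shift if necessary.

**Proposition 4.** *For each $L>0$ there is $C_L$, depending only on $L$ and the structural constants, with the following property. If $t_0,\delta>0$ and*
$$
t_0+2\delta\le t_*,\qquad t_*+\delta\le\min\{T,t_0+1\},\qquad Q(t_0)\,\delta^\beta\le L,
$$
*then $M(t_*)\le C_L\Psi(\delta)$.*

*Proof.* For $a\in\mathbb R^n$, let $B_\sigma$ denote the ball with centre $a$ and radius $\sigma^{1/\alpha}$.

**Step 1: energy bounds at all scales.** We claim that, with $\Lambda=C(1+L)$,
$$
\int_{t-\sigma}^t\int_{B_\sigma}\Bigl(|u_t|^2+\frac{G(|u|)}\sigma\Bigr)\le\Lambda W(\sigma) \tag{4.1}
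$$
for all $a$, all $t\in[t_*-\delta,t_*]$ and all $0<\sigma\le\delta$.

Use Theorem 3 with $b=t+\sigma$. This is allowed on $[t_0,t]$, since $b\le\min\{T,t_0+1\}$. Note also that $t-\sigma\ge t_0$.

At time $t_0$ we have $\rho\le C\rho_{a,1}$, so $\mathcal J(t_0)\le C(1+Q(t_0))$. By (3.2), $\mathcal J(t)\ge-C\sigma^\beta W(\sigma)$. On $B_\sigma\times[t-\sigma,t]$ we have $\sigma\le\tau\le2\sigma$ and $\rho\ge c$. Integrating (3.1) thus bounds the left side of (4.1) by
$$
C\sigma^{-\beta}(1+Q(t_0))+CW(\sigma).
$$
By (2.3), $\sigma^{-\beta}\le C\sigma^\beta W(\sigma)$. This proves (4.1).

**Step 2: smallness at small scales.** We claim that for each $\eta\in(0,1)$ there is $\theta\in(0,\frac12]$, depending only on $\eta$, $\Lambda$ and the structural constants, such that
$$
\sigma^{-n/\alpha}\int_{B_\sigma}|u(t)|^2\le C\eta\,\Psi(\sigma)^2 \tag{4.2}
$$
for all $a$, all $t\in[t_*-\delta,t_*]$ and all $0<\sigma\le\theta\delta$.

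Let $\sigma\le r\le\delta$. By (4.1) at scale $r$, there is $t'\in[t-r,t]$ with
$$
\int_{B_r}G(|u(t')|)\le\Lambda W(r).
$$
By (4.1) at scale $\delta$ and Cauchy–Schwarz in time,
$$
\int_{B_\sigma}|u(t)-u(t')|^2\le r\Lambda W(\delta).
$$
By (2.2), $s^2\le\eta\Psi(\sigma)^2+C_\eta\,\sigma G(s)$ for all $s\ge0$. Apply this to $s=|u(t')|$, and combine it with the last two bounds and (2.3):
$$
\frac1{\sigma W(\sigma)}\int_{B_\sigma}|u(t)|^2\le C\eta+C_\eta\Lambda\Bigl(\frac\sigma r\Bigr)^{2\beta}+C\Lambda\,\frac r\sigma\Bigl(\frac\sigma\delta\Bigr)^{2\beta}.
$$
Take $r=\ell\sigma$, with $\ell\ge2$ so large that the second term is at most $\eta$. Then take $\theta\le1/\ell$ so small that the third term is at most $\eta$ for $\sigma\le\theta\delta$. Since $\sigma W(\sigma)=\sigma^{n/\alpha}\Psi(\sigma)^2$, this proves (4.2).

Cover $\mathbb R^n$ by a lattice of balls of radius $\sigma^{1/\alpha}$. From (1.2), (4.2) and Cauchy–Schwarz we obtain, for the same $t$ and $\sigma$,
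$$
\|S(\sigma)u(t)\|_\infty\le C\eta^{1/2}\Psi(\sigma). \tag{4.3}
$$

**Step 3: doubling.** Let $\sigma\le\theta\delta$ and $[t-\sigma,t]\subset[t_*-\delta,t_*]$. Suppose that $M\le\Psi(\sigma/2)$ on $[t-\sigma,t]$. Then $|f(x,u)|\le C\Psi(\sigma)/\sigma$ there, by (H1), (H2) and (2.1).

For $\kappa\in(0,1)$, Duhamel's formula from time $t-\kappa\sigma$, together with (4.3) and (2.1), gives
$$
M(t)\le C\bigl(\eta^{1/2}\kappa^{-1/(p_1-1)}+\kappa\bigr)\Psi(\sigma).
$$
Fix first $\kappa$ and then $\eta$, both structural, so that the right side is at most $\Psi(\sigma)$. This also fixes $\theta$. For such $t$ and $\sigma$ we have proved
$$
M(t)>\Psi(\sigma)\ \Longrightarrow\ M(t')>\Psi(\sigma/2)\ \text{ for some }t'\in[t-\sigma,t]. \tag{4.4}
$$

Suppose that $M(t_*)>\Psi(\theta\delta)$. Apply (4.4) repeatedly, with $\sigma=2^{-k}\theta\delta$, $k=0,1,\dots$ These lengths sum to $2\theta\delta\le\delta$, so all the intervals stay in $[t_*-\delta,t_*]$. We obtain times in this interval at which $M$ exceeds $\Psi(2^{-k}\theta\delta)\to\infty$. This is impossible, since $t_*<T$.

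Hence $M(t_*)\le\Psi(\theta\delta)\le C_L\Psi(\delta)$. ∎

## 5. Proof of Theorem 1

Put $\bar f(r)=1+\sup\{|f(x,z)|:x\in\mathbb R^n,\ |z|\le r\}$. This function is nondecreasing, and $\bar f\le C(1+g)$.

For $s<t$, Duhamel's formula gives $M(t)\le y(t):=M(s)+\int_s^t\bar f(M)$, and $y'\le\bar f(y)$. Therefore
$$
\int_{M(s)}^{M(t)}\frac{dr}{\bar f(r)}\le t-s. \tag{5.1}
$$

**(a)** Let $\|u_0\|_\infty\le M_0$, and first assume $T\le1$. By (5.1), there is $t_1\in(0,1]$, depending only on $M_0$ and the structural constants, such that $M(t)\le M_0+1$ for $t\le t_1$, $t<T$. This proves the estimate for such $t$, since $\Psi(T-t)\ge\Psi(1)$.

For $t_1<t<T$, take $t_0=t_1/2$ and $\delta=\min\{t_1/4,T-t\}$. By (2.7), $Q(t_0)\le C(M_0)$. Proposition 4 gives $M(t)\le C(M_0)\Psi(\delta)$. Since $\delta\ge t_1(T-t)/4$, (2.1) gives the claim.

If $T>1$, apply this case successively on $[k/2,k/2+1)$ for $k=0,1,\dots$, as long as $k/2+1<T$. Each application bounds $u$ on $[k/2,(k+1)/2]$. A last application on the remaining interval finishes the proof.

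**(b)** Fix $t_0\in(0,T)$ with $T-t_0\le1$. For $t$ close to $T$, Proposition 4 applies with $t_*=t$, $\delta=T-t$ and $L=1$. This is the upper bound.

Since $M$ is unbounded, (5.1) gives
$$
\int_{M(s)}^\infty\frac{dr}{\bar f(r)}\le T-s. \tag{5.2}
$$
Hence $M(s)\to\infty$, and $\Theta(M(s))\le C(T-s)$ for $s$ near $T$. The lower bound follows from (2.1).

**(c)** Here constants may depend on $M_0$ and on a bound for $|\Omega|$. For $t\le1$, apply (a) on $[0,\min\{T,2\})$.

Let $1<t<T$. By (2.6), $E[1]$ is nonincreasing. By (a) and (2.7) with $\omega\equiv1$, $E[1](1/4)\le C$. Put $Y=\int|u|^2$. Then (3.3) with $\phi\equiv1$ and Jensen's inequality give, on $[1/4,T)$,
$$
Y'\ge c\int\bigl(\Gamma(u)+G(|u|)\bigr)-C\ge c'Y^\nu-C'.
$$
Since $Y$ stays finite on $[t-\frac12,t]$ and $\nu>1$, we must have $Y(t-\frac12)\le C$. Integrating the first inequality over $[t-\frac34,t-\frac12]$, we find $t_0$ in this interval with $Q(t_0)\le C$. Proposition 4 with $\delta=\min\{\frac14,T-t\}$, and (2.1), complete the proof. ∎

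## 6. Proof of Theorem 2

We use two known results.

**Regular variation** [BGT, §1.5]. Under (1.3):

* the convergence in (1.3) is locally uniform on $\mathbb R$, and hence $\bar f(r)\sim f(r)$ as $r\to\infty$;
* Potter's bounds give (H1) for $f$ at large $s$, for any $p_1<p<p_2$;
* Karamata's theorem gives $zf(z)/F(z)\to p+1$ as $|z|\to\infty$.

Also $f(-s)\sim-f(s)$. So (H1) and (H2) hold, with $p_1,p_2$ close to $p$ and $2<\mu<p+1$. Karamata's theorem and inversion further give, as $\tau\to0$,
$$
\frac{\tau f(\Psi(\tau))}{\Psi(\tau)}\to\frac1{p-1},\qquad \frac{\Psi(\lambda\tau)}{\Psi(\tau)}\to\lambda^{-\frac1{p-1}}\quad(\lambda>0). \tag{6.1}
$$

**The Merle–Zaag Liouville theorem** [MZ]. Let $p>1$ and $(n-2)p<n+2$. Every real solution of $U_s=\Delta U+|U|^{p-1}U$ on $\mathbb R^n\times(-\infty,0)$ with $|U|\le C|s|^{-1/(p-1)}$ is independent of the space variable.

In this section constants may depend on $u$. By interior regularity, $u$ is continuous in $\Omega\times(0,T)$. By Theorem 1, $M(t)\le C\Psi(T-t)$.

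### 6.1 Nondegeneracy

The next lemma is a variant of the nondegeneracy theorem of Giga and Kohn [GK2]. For $0<\tau<\min\{1,T\}$ put
$$
X_a(\tau)=1+\bigl\|e^{-|\cdot-a|/\sqrt\tau}\,u(T-\tau)\bigr\|_\infty .
$$

**Lemma 5.** *There is $\eta>0$ such that $X_a(\tau)>\eta\Psi(\tau)$ for every blow-up point $a\in\overline\Omega$ and every such $\tau$.*

*Proof.* Let $0<\theta\le p_1^{-2}$, $a\in\mathbb R^n$ and $w=e^{|x-a|/\sqrt\tau}$. Since $S(t)$ is dominated by the Gaussian kernel,
$$
S(t)w^k\le C_0w^k\qquad(0<t\le\tau,\ k\in\{1,p_1\}).
$$
On $[T-\tau,T-\theta\tau]$ we have $|u|\le C_\theta\Psi(\tau)$. So (H1), (H2) and (2.1) give
$$
|f(u)|\le K+C_\theta\,\tau^{-1}\Psi(\tau)^{1-p_1}|u|^{p_1}\le K+C'_\theta\,\tau^{-1}|u| . \tag{6.2}
$$
Duhamel's formula and Gronwall's inequality for $\|u(t)/w\|_\infty$ yield
$$
|u(t)|\le C_\theta X_a(\tau)\,w\qquad(T-\tau\le t\le T-\theta\tau). \tag{6.3}
$$
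Insert this in the first bound of (6.2) and use Duhamel's formula again. Since $w\le w^{p_1}\le e^{|x-a|/\sqrt{\theta\tau}}$, we get
$$
X_a(\theta\tau)\le\Bigl[C_1+C_\theta\Bigl(\frac{X_a(\tau)}{\Psi(\tau)}\Bigr)^{p_1-1}\Bigr]X_a(\tau). \tag{6.4}
$$
Here $C_1=C_0+K+1$ does not depend on $\theta$, and neither constant depends on $a$ or $\tau$.

Using (2.1), fix $\theta$ so small that $2C_1\le\theta^{-1/(2p_2)}$ and $2C_1\Psi(\sigma)\le\Psi(\theta\sigma)$ for all $\sigma$. Then fix $\eta$ with $C_\theta(3\eta)^{p_1-1}\le C_1$.

Suppose that $X_a(\tau)\le\eta\Psi(\tau)$ for some $\tau$, which we now fix. For $|a'-a|\le\sqrt\tau$ we have $X_{a'}(\tau)\le3\eta\Psi(\tau)$. By (6.4) and induction,
$$
X_{a'}(\theta^k\tau)\le(2C_1)^k\,3\eta\Psi(\tau)\le3\eta\Psi(\theta^k\tau)\qquad(k\ge0).
$$
Apply (6.3) with centre $a'$ and scale $\theta^k\tau$, and evaluate at $x=a'$. This gives $|u(a',t)|\le C(T-t)^{-1/(2p_2)}$ for $t\ge T-\tau$. Hence $|f(u)|\le C(T-t)^{-1/2}$ in $B(a,\sqrt\tau)$, and this bound is integrable in time.

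Everywhere in $\Omega$ we have $|f(u)|\le C(T-t)^{-p_1/(p_1-1)}$. For $x\in B(a,\sqrt\tau/2)$, the part of the Duhamel integrand at time $s$ that comes from outside $B(a,\sqrt\tau)$ is therefore at most
$$
Ce^{-c\tau/(T-s)}(T-s)^{-p_1/(p_1-1)},
$$
which is bounded. So $u$ is bounded in $B(a,\sqrt\tau/2)$ up to time $T$, and $a$ is not a blow-up point. ∎

### 6.2 Rescaled limits

Given $\tau_j\to0$ and $a_j\in\overline\Omega$, put
$$
u_j(y,s)=\frac{u(a_j+\sqrt{\tau_j}\,y,\;T+\tau_js)}{\Psi(\tau_j)},\qquad d_j=\frac{\operatorname{dist}(a_j,\partial\Omega)}{\sqrt{\tau_j}},
$$
with $d_j=\infty$ if $\Omega=\mathbb R^n$. Convergence below is locally uniform on $\mathbb R^n\times(-\infty,0)$.

**Lemma 6.** *(i) If $d_j\to\infty$, a subsequence of $(u_j)$ converges either to $0$ or to $\pm(s_0-s)^{-1/(p-1)}$ for some $s_0\ge0$.*

*(ii) If $\Omega$ is a $C^1$ domain with compact boundary and $(d_j)$ is bounded, a subsequence converges to $0$.*

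*Proof.* We have $|u_j(y,s)|\le C\Psi(\tau_j|s|)/\Psi(\tau_j)$. In the rescaled domain,
$$
\partial_su_j-\Delta u_j=\frac{\tau_jf(\Psi(\tau_j))}{\Psi(\tau_j)}\cdot\frac{f(\Psi(\tau_j)u_j)}{f(\Psi(\tau_j))}.
$$
The right side is bounded, uniformly in $j$, for $s$ in compact subsets of $(-\infty,0)$.

In case (i), interior Hölder estimates give a convergent subsequence. By (6.1) and the locally uniform convergence in (1.3), the limit satisfies
$$
U_s=\Delta U+\frac{|U|^{p-1}U}{p-1},\qquad|U|\le C|s|^{-1/(p-1)}. \tag{6.5}
$$
It is a classical solution by parabolic regularity. The Merle–Zaag theorem, applied to a constant multiple of $U$, shows that $U$ depends only on $s$. Solving the ODE gives (i).

In case (ii), the rescaled domains converge locally, along a subsequence, to a half-space $H$. Their complements satisfy a uniform measure density condition at boundary points. The boundary Hölder estimate [LSU, Ch. III, Theorem 10.1] therefore makes the zero extensions $u_j$ locally equicontinuous.

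A subsequential limit $U$ is continuous, vanishes outside $H$, and satisfies (6.5) in $H$. The limiting nonlinearity is odd, so the odd reflection of $U|_H$ satisfies (6.5) on all of $\mathbb R^n$. This reflection is independent of $y$ and vanishes on $\partial H$. Hence $U=0$. ∎

### 6.3 Conclusion

Let $a$ be a blow-up point, take $a_j=a$, and let $U$ be a limit given by Lemma 6. Fix $s<0$ and apply Lemma 5 with $\tau=\tau_j|s|$. The functions $u_j(\cdot,s)$ are uniformly bounded on $\mathbb R^n$ and converge locally uniformly. By (6.1) we obtain
$$
\sup_y\,e^{-|y|/\sqrt{|s|}}\,|U(y,s)|\ge\eta\,|s|^{-1/(p-1)}\qquad\text{for all }s<0. \tag{6.6}
$$

**(a)** If $a\in\Omega$, then $d_j\to\infty$. Letting $s\to0$ in (6.6) excludes both $U=0$ and $s_0>0$. So every sequence $\tau_j\to0$ has a subsequence along which $u_j(\cdot,-1)$ tends to $1$ or to $-1$. The continuous function $t\mapsto u(a,t)/\Psi(T-t)$ has a connected set of limit points as $t\to T$. Hence the sign does not depend on the subsequence.

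**(b)** At a boundary blow-up point, Lemma 6(ii) would contradict (6.6). So there is no such point.

Next, given $\tau_j\to0$, choose $a_j\in\Omega$ with $|u(a_j,T-\tau_j)|\ge M(T-\tau_j)-1$. Along a subsequence one of the two cases of Lemma 6 applies, and in both $|U(0,-1)|\le1$. Thus
$$
\limsup_{t\to T}\frac{M(t)}{\Psi(T-t)}\le1 .
$$
Conversely, (5.2) and $\bar f\sim f$ give $\Theta(M(t))\le(1+o(1))(T-t)$. By (6.1) and the monotonicity of $\Psi$, the lower limit of $M(t)/\Psi(T-t)$ is at least $1$. ∎

## References

[BG] R. M. Blumenthal, R. K. Getoor, Some theorems on stable processes, *Trans. Amer. Math. Soc.* 95 (1960).

[BGT] N. H. Bingham, C. M. Goldie, J. L. Teugels, *Regular Variation*, Cambridge Univ. Press, 1987.

[C] L. D. Chabi, Asymptotic blow-up behavior for the semilinear heat equation with non scale invariant nonlinearity, arXiv:2409.12660.

[D] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge Univ. Press, 1989.

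[FII] Y. Fujishima, R. Ichiya, N. Ioku, Nondegeneracy and asymptotic behavior of type I blow-up for semilinear heat equations with general nonlinearities, arXiv:2610.19332.

[GK1] Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, *Indiana Univ. Math. J.* 36 (1987).

[GK2] Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, *Comm. Pure Appl. Math.* 42 (1989).

[GMS] Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, *Indiana Univ. Math. J.* 53 (2004); On blow-up rate for sign-changing solutions in a convex domain, *Math. Methods Appl. Sci.* 27 (2004).

[HZ] M. A. Hamza, H. Zaag, The blow-up rate for a non-scaling invariant semilinear heat equation, *Arch. Ration. Mech. Anal.* 244 (2022); arXiv:2102.00768.

[L] H. A. Levine, Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+F(u)$, *Arch. Rational Mech. Anal.* 51 (1973).

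[LSU] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.

[MTZ] H. Miura, J. Takahashi, E. Zhanpeisov, Blow-up rate for the subcritical semilinear heat equation in non-convex domains, arXiv:2510.17229.

[MZ] F. Merle, H. Zaag, A Liouville theorem for vector-valued nonlinear heat equations and applications, *Math. Ann.* 316 (2000).

[N] V. T. Nguyen, On the blow-up results for a class of strongly perturbed semilinear heat equations, arXiv:1404.4018.

[NZ] V. T. Nguyen, H. Zaag, Blow-up results for a strongly perturbed semilinear heat equation: theoretical analysis and numerical method, arXiv:1410.4079.

[PQS] P. Poláčik, P. Quittner, Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations, *Indiana Univ. Math. J.* 56 (2007).

[Q1] P. Quittner, Continuity of the blow-up time and a priori bounds for solutions in superlinear parabolic problems, *Houston J. Math.* 29 (2003).

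[Q2] P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, *Duke Math. J.* 170 (2021).

[Q3] P. Quittner, A priori estimates of solutions to local and nonlocal superlinear parabolic problems, arXiv:2412.05855.

[QS1] P. Quittner, Ph. Souplet, Liouville theorems and universal estimates for superlinear parabolic problems without scale invariance, arXiv:2409.20049.

[QS2] P. Quittner, Ph. Souplet, Oscillatory blow-up and gradient estimates for semilinear heat equations, arXiv:2608.14257.

[Sc] R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, *J. Funct. Anal.* 263 (2012).

[S1] Ph. Souplet, Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\mathbb R^n$, *J. Funct. Anal.* 272 (2017).

[S2] Ph. Souplet, Universal estimates and Liouville theorems for superlinear problems without scale invariance, arXiv:2202.02955.
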